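\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathbb T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
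\newcommand{\fm}{\mathfrak m}

\title{Derived diamond operators and the dual Selmer group\\ for $\GL_n$ over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khare and Ronchetti conjectured that the derived Hecke action at $p$ on the ordinary cohomology of a cusp form factors through a faithful action of the exterior algebra on the dual of a dual Selmer group. We prove their conjecture for $\GL_n$ over $\Q$, assuming no conjecture of Leopoldt type and nothing about the residual representation. We show that Hida's complex, completed at the cusp form, is a Koszul complex on equations for the ordinary deformation ring. It follows that the derived Hecke action generates the cohomology over its bottom degree exactly when this ring is smooth of the expected dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Leopoldt's conjecture predicts that the units of a number field stay independent after localization at $p$. It has a non-abelian counterpart, which goes back to Hida \cite{Hi}. Let $\pi$ be a $p$-ordinary cohomological cuspidal representation of a split group with maximal torus $T$, and let $\rho$ be its Galois representation. The units are replaced by the dual Selmer group $V=H^1_f(\Q,\ad\rho(1))$. The transpose of the $p$-adic regulator becomes a map
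\[\Phi:\ft=\operatorname{Hom}(T(1+p\Z_p),E)\longrightarrow V^\vee ,\]
where $E$ is the coefficient field, and one expects $\Phi$ to be surjective.

Inspired by Venkatesh's derived Hecke algebra \cite{Ve}, Khare and Ronchetti \cite{KR} let $\bigwedge^*\ft$ act by \emph{derived diamond operators} on the $\pi$-part $H^*_\pi$ of ordinary cohomology. They make the following conjecture.

\begin{conj}[{\cite[Introduction and Conjecture 8.4]{KR}}]
The derived diamond action is the composite of $\bigwedge^*\Phi$ with a faithful action of $\bigwedge^*V^\vee$ on $H^*_\pi$.
\end{conj}

They obtain the factorization from two assumptions on the ordinary deformation ring $R^\ord$ of $\rho$: that it is a Hecke algebra, and that it has the expected dimension. They obtain the whole conjecture if $R^\ord$ is also smooth \cite[Theorems 8.5, 8.8]{KR}. The assumptions on dimension and smoothness are conjectures of Leopoldt type. We remove all three assumptions for $\GL_n$.

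\subsection*{Main results}

Let $n\ge3$ and let $p$ be odd. Let $\pi$ be a cuspidal representation of $\GL_n(\mathbb A_\Q)$ which is unramified and ordinary at $p$, and contributes to cohomology with constant coefficients at a neat tame level $K^p$. Let $\Sigma\ni p$ be a finite set of primes outside which $K^p$ is hyperspecial. Put
\[q_0=\lfloor n^2/4\rfloor,\qquad l_0=\lfloor (n-1)/2\rfloor,\qquad m=\dim(\pi^{\infty,p})^{K^p}.\]
The conjecture is formulated for $\rho$ having the properties listed in \cite[Conjecture 7.1]{KR}. We need two of them, and assume them throughout:
\begin{equation}\tag{H}\label{H}
\rho\text{ is absolutely irreducible, and }H^2(\Q_\ell,\ad\rho)=0\text{ for }\ell\in\Sigma\setminus\{p\}.
\end{equation}

\begin{thmA}\label{A}
The conjecture of Khare and Ronchetti holds for $\pi$. More precisely:
\begin{enumerate}
\item $H^1_f(\Q,\ad\rho)=0$ and $\dim V=l_0$.
\item There is a graded action of $\bigwedge^*V^\vee$ on $H^*_\pi$, for which $H^*_\pi$ is freely generated by $H^{q_0}_\pi$, and whose composite with $\bigwedge^*\Phi$ is the derived diamond action.
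\item Let $\delta=\dim\operatorname{coker}\Phi$. The subspace $(\bigwedge^i\ft)H^{q_0}_\pi$ of $H_\pi^{q_0+i}$ has dimension $m\binom{l_0-\delta}{i}$. The derived diamond operators generate $H^*_\pi$ over its bottom degree if and only if $\delta=0$, if and only if $R^\ord$ is smooth of dimension $n-l_0$.
\end{enumerate}
\end{thmA}

We deduce this from a description of Hida's complex. Let $\hL\cong E[[X_1,\dots,X_n]]$ be the completed local ring of weight space at the trivial weight. Let $F_\pi$ be the $\pi$-part of the ordinary complex over $\hL$, and let $\TT_\pi\subset\End_{D(\hL)}(F_\pi)$ be the Hecke algebra.

\begin{thmA}\label{B}
There are $f_1,\dots,f_{l_0}$ in the maximal ideal of $\hL$ such that $F_\pi$ is a sum of $m$ copies of the Koszul complex of $(f_1,\dots,f_{l_0})$, placed in degrees $[q_0,q_0+l_0]$, and
\[R^\ord\cong\hL/(f_1,\dots,f_{l_0})\cong\TT_\pi .\]
\end{thmA}

In particular Hypothesis 8.1 of \cite{KR} is true. We do not know whether the $f_i$ form a regular sequence, and the proof of Theorem \ref{A} does not need this.

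Some comments on earlier work, and on what is not proved, are in order.

\begin{itemize}
\item The idea of replacing the dimension conjecture by patching comes from \cite{KR}, where joint work with Allen on the factorization statement is announced. We are not aware that it has appeared. Hansen and Thorne \cite{HT} obtain a complete intersection presentation of the eigenvariety assuming the dimension conjecture.

\item Over CM fields, the vanishing of $H^1_f(\ad\rho)$ was proved by A'Campo \cite{AC} under residual hypotheses, and by A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} when $\rho$ has enormous image. So Theorem \ref{A}(1) is new only when the image is not enormous. These papers give $R=\TT$ up to a nilpotent ideal, which does not suffice for Theorem \ref{B} or for faithfulness. Molin \cite{Mo} constructs, also over CM fields, a free action of a derived deformation ring. That action goes in the direction opposite to the derived Hecke action.

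\item We construct Galois representations with the degree-shifting method of \cite[\S5]{ACC}, applied to $\Sp_{2n}$. The vanishing theorem that it needs is proved by the method of \cite{CGH,CGJ}. We patch as in Calegari--Geraghty \cite{CG}, using ultrafilters to handle unbounded ranks as in \cite{Pan,NT2,AHTW}. The use of parahoric level at Taylor--Wiles primes, to reach all irreducible $\rho$, follows Thorne \cite{Th}.

\item We do not prove that $\delta=0$ in general. As Appendix \ref{app} shows, this would contain open cases of Leopoldt's conjecture. There we also prove $\delta=0$ for a family of $\pi$ with $l_0$ arbitrarily large. If $\delta>0$, the action in Theorem \ref{A}(2) depends on a choice away from the image of $\Phi$, and we do not compare it with Venkatesh's tame operators. We do not treat groups other than $\GL_n$.

\item Like Scholze's theorem over $\Q$ \cite{Sch}, our results rest on Arthur's classification for $\Sp_{2n}$ \cite{Ar}. For its last outstanding input, the twisted weighted fundamental lemma, see \cite{HD}.
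\end{itemize}

\subsection{Notation}

Fix $\overline\Q_p\cong\mathbb C$ and a finite extension $E/\Q_p$ with integers $\OO$, which we enlarge when necessary. We write $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. Frobenius elements are geometric and correspond to uniformizers, and we identify characters by class field theory. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We identify $\ad\rho$ with its dual by the trace form. The characteristic polynomial of $\rho(\Frob_\ell)$ is the value at $\pi$ of
\[P_\ell(X)=\sum_i(-1)^i\ell^{i(i-1)/2}T_{\ell,i}X^{n-i}.\]

Determinants are continuous determinants in the sense of Chenevier \cite{Ch}. Given a $B$-valued determinant of a group $\Gamma$ and $x\in B[\Gamma]$, we write $x\sim0$ if $\tr(\gamma x)=0$ for all $\gamma\in\Gamma$.

We regard $\GL_n$ as the Levi factor of the Siegel parabolic $P\subset\Sp_{2n}$. The two groups share the diagonal torus $T$, and we use the upper triangular Borel subgroups. Put $T_b=T(1+p^b\Z_p)$ and $\Lambda=\OO[[T_1]]$. Then $\hL$ is the completion of $\Lambda[1/p]$ at the augmentation ideal, and its tangent space is $\ft$. The locally symmetric spaces of $\GL_n$, formed with $\mathrm O(n)\mathbb R_{>0}$, are denoted by $Y$. Those of $\Sp_{2n}$ are denoted by $X$. With $d=n(n+1)/2$, they have real dimensions $d-1$ and $2d$. The symbol $\partial$ denotes the Borel--Serre boundary.

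\subsection{Outline of the paper}

Section \ref{s2} recalls Hida theory. Section \ref{s3} treats $\Sp_{2n}$, and Section \ref{s4} deduces local-global compatibility for $\GL_n$, with no nilpotent ideal at the base level. In Section \ref{s5} we choose Taylor--Wiles primes, and in Section \ref{s6} we patch. The main theorems are proved in Section \ref{s7}.

\section{Ordinary cohomology and derived diamond operators}\label{s2}

\subsection{Hida's complexes}

For either group, let $N_0$ be the group of $\Z_p$-points of the unipotent radical of the Borel. Let $Z$ be the tower at $p$ of locally symmetric spaces of a fixed neat tame level, or of their boundaries, or of a boundary stratum. Its completed cohomology $R\Gamma(Z,\OO/p^b)$ is a complex of smooth representations. The elements $z\in T(\Q_p)$ with $zN_0z^{-1}\subset N_0$ act on its $T_bN_0$-cohomology by the operators $[N_0zN_0]$. Inverting them gives the ordinary part. Put
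\[H^i(Z,\Lambda)=\varprojlim_bH^i\big(T_bN_0,R\Gamma(Z,\OO/p^b)\big)^\ord ,\]
the limit being taken under corestriction. Define $H^i_c(Z,\Lambda)$ in the same way, and let $H^i_!$ be the image of $H^i_c$ in $H^i$. We write $\theta=(\theta_1,\dots,\theta_n)$ for the action of $T(\Q_p)=(\Q_p^\times)^n$ on these groups.

By Hida theory (see \cite[\S6]{KT} and \cite[\S2]{KR}) the groups $H^*$ and $H^*_c$ are computed by perfect complexes of $\Lambda$-modules, on which Hecke operators act up to homotopy. The specialization at a dominant weight $\kappa$ computes ordinary cohomology with coefficients in the algebraic representation $V_\kappa$, at pro-$p$ Iwahori level. We always take minimal models. If an ideal kills the cohomology of a complex of projective modules in degrees $[0,d-1]$, then its $d$-th power acts by null-homotopic maps.

For $\GL_n$ we put $\chi_i=\epsilon^{1-i}\theta_i$.

\subsection{The $\pi$-part}\label{pipart}

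Let $C$ be the complex for $Y$ at tame level $K^p$, and $H^*_\pi$ the generalized eigenspace of $\pi$ in $H^*(C\otimes_\Lambda E)$. By \cite{Fr} and strong multiplicity one it consists of cuspidal classes. The ordinary part of $\pi_p$ is a line, so \cite[Lemme 3.14]{Cl} gives
\[H^*_\pi=(\pi^{\infty,p})^{K^p}\otimes H^*_1,\qquad\dim H_1^{q_0+i}=\binom{l_0}{i}.\]
The complex $F_\pi$ is the corresponding summand of $C\otimes\hL$.

The Hecke algebra at $\Sigma\setminus\{p\}$ surjects onto the endomorphisms of the first factor. Fix an element $u_\Sigma$ mapping to an idempotent of rank one. It cuts out a summand $F_1$ of $F_\pi$ with $F_1\otimes E=H_1^*$. Elements mapping to matrix units give a Hecke-equivariant map $F_1^{\oplus m}\to F_\pi$. This is an isomorphism modulo the maximal ideal, hence an isomorphism. For the same reason $F_1$ is unchanged if we shrink $K^p$ at $\Sigma$. So we assume that $K^p$ is a principal congruence subgroup of level at least $3$.

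The derived diamond action is the action of $\operatorname{Ext}^*_{\hL}(E,E)=\bigwedge^*\ft$ on $H^*(F_\pi\otimes E)$ \cite[\S4.2]{KR}. Thus $v\in\ft$ acts by the connecting map attached to the homomorphism $\hL\to E[\varepsilon]$ with derivative $v$.

\subsection{Auxiliary level}

An \emph{auxiliary datum} of level $N\ge1$ is a finite set $Q$ of primes $q\notin\Sigma$ with $q\equiv1\bmod p^N$, each equipped with an integer $a=a_q\in[1,n]$. Let $\mathfrak p_q\subset\GL_n(\Z_q)$ be the standard parahoric with Levi factor $L=\GL_a\times\GL_{n-a}$. The determinant of the first block maps $\mathfrak p_q$ onto the quotient $\Delta_q$ of $\mathbb F_q^\times$ of order $p^N$. Let $\mathfrak p^1_q$ be the kernel. Let $\eta_q$ be the character of inertia at $q$ with values in $\Delta_q$, and $\phi_q$ a Frobenius lift corresponding to $q\in\Q_q^\times$.

The operators $U_{q,i}=[\mathfrak p_q^1\operatorname{diag}(q1_i,1_{n-i})\mathfrak p_q^1]$ commute with each other and with $\Delta_q$, since they come from the positive part of a commutative Hecke algebra of $L$. Where $U_{q,a}$ is invertible, put
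\[P_{q,1}=\sum_{i=0}^a(-1)^iq^{i(i-1)/2}U_{q,i}X^{a-i},\qquad
P_{q,2}=\sum_{i=0}^{n-a}(-1)^iq^{ai+i(i-1)/2}\frac{U_{q,a+i}}{U_{q,a}}X^{n-a-i}.\]

Let $Y_Q$ be the tower with level $\mathfrak p^1_q$ at $q\in Q$, and put $\Delta_Q=\prod\Delta_q$. Then $H^*(Y_Q,\Lambda)$ is computed by a complex $C_Q$ of finite free $\Lambda[\Delta_Q]$-modules in degrees $[0,d-1]$. Its $\Delta_Q$-coinvariants give the complex of level $\prod\mathfrak p_q$. Let $\TT_Q$ be the profinite completion of the abstract $\Lambda[\Delta_Q]$-algebra generated by $\theta$, the $U_{q,i}$, and the spherical operators outside $\Sigma\cup Q$. It acts on $C_Q$ up to homotopy.

\section{Ordinary cohomology of Siegel varieties}\label{s3}

In this section the tame level lies in a principal congruence subgroup of $\Sp_{2n}$ of level at least $3$.

\subsection{A vanishing theorem}

Let $\wt B$ be the Borel of $\Sp_{2n}$, let $K(p)=\ker(\Sp_{2n}(\Z_p)\to\Sp_{2n}(\Fp))$, and put $B_1=\wt B(\Z_p)\cap K(p)$.

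\begin{prop}\label{van}
We have $\varinjlim_{K_p\supset B_1}H^i_c(X_{K_p},\Fp)=0$ for $i>d$.
\end{prop}

With $N_0$ in place of $B_1$ this is the main theorem of \cite{CGJ}. The next lemma allows us to include the torus.

\begin{lem}\label{grp}
Let $J\subset H\subset H'$ be pro-$p$ groups with $J$ normal in $H'$. Suppose that $H'/J=\Gamma\ltimes\Z_p$ and $H/J=\Gamma$, where $\Gamma=1+p\Z_p$ acts by multiplication. Let $M$ be a smooth $\Fp[H']$-module. If $H^i(H,M)=0$ for $i>k$, then $H^i(H',M)=0$ for $i>k+1$.
\end{lem}

\begin{proof}
Put $M^i=H^i(J,M)$. As $\Gamma\cong\Z_p$, there are exact sequences
\[0\to H^1(\Gamma,M^{i-1})\to H^i(H,M)\to (M^i)^\Gamma\to0 .\]
So $M^i=0$ for $i>k$, and $H^1(\Gamma,M^k)=0$. The only possible contribution to $H^i(H',M)$ with $i>k+1$ is therefore $H^1(\Gamma,H^1(\Z_p,M^k))$. Since $\Gamma$ acts trivially on $\Z_p/p$, the $\Gamma$-module $H^1(\Z_p,M^k)$ is a quotient of $M^k$. We conclude because $H^1(\Gamma,-)$ is right exact.
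\end{proof}

\begin{proof}[Proof of Proposition \ref{van}]
For a closed subgroup $H\subset K(p)$, let $\mathcal X_H$ be the limit of the adic minimal compactifications over $\mathbb C_p$ of level $K_p\supset H$. Let $\mathcal F$ be the extension by zero of $\OO^+/p$ from the interior. We work with almost $\OO_{\mathbb C_p}$-modules. By the primitive comparison theorem, as in \cite[Theorem IV.2.1]{Sch}, we must show that $H^i(\mathcal X_{B_1},\mathcal F)=0$ for $i>d$.

Let $\mathrm{Fl}$ be the Lagrangian Grassmannian over $\overline{\mathbb F}_p$. The Hodge--Tate period map followed by specialization is $K(p)$-invariant. So it gives continuous maps $f_H:|\mathcal X_H|\to\mathrm{Fl}$. Let $P'$ be a Weyl conjugate of $P$, and let $\Omega$ be a basic affine open subset of the open $P'$-orbit in $\mathrm{Fl}$. We claim that
\begin{equation}\label{acyc}
H^i(f_H^{-1}\Omega,\mathcal F)=0\qquad\text{for } i>0\text{ and } H\subset P'(\Z_p)\cap K(p).
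\end{equation}

Conjugate by a Weyl element, and then by a high power of $\operatorname{diag}(p1_n,p^{-1}1_n)$. This moves $H$ into $P(\Z_p)$, and moves $f_H^{-1}\Omega$ into the anticanonical neighbourhood of the ordinary locus \cite[proof of Theorem III.3.18]{Sch}. At the level of any closed subgroup of $P(\Z_p)$, this neighbourhood is affinoid perfectoid and is a limit of affinoids of finite level \cite[\S3]{CGH}. At full infinite level our subset is defined in it by conditions $|g_1|=1$ and $|g_2|,\dots,|g_k|\le1$. By approximation we may take the $g_j$ of finite level. The subset is $H$-stable. Hence it is also defined by asking that the elementary symmetric functions of the $H$-orbit of each $g_j$ have absolute value at most $1$, and that the product of the orbit of $g_1$ have absolute value $1$. So it is a rational subset at level $H$, and is affinoid perfectoid. Its boundary is Zariski closed, so the restriction of $\OO^+$ to the boundary is almost surjective \cite[Theorem 7.4, Remark 7.5]{BS}. As $\OO^+/p$ is almost acyclic on affinoid perfectoids, \eqref{acyc} follows.

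Let $x$ lie in a Schubert cell of dimension $e$. Let $P'$ be opposite to the stabilizer of the $T$-fixed point of that cell. Then $x$ lies in the open $P'$-orbit, and exactly $d-e$ roots of $\wt B$ do not belong to $P'$. Let $M$ be the stalk at $x$ of $f_{\{1\}*}\mathcal F$. The tower is \'etale over the interior, so Hochschild--Serre and \eqref{acyc} for $H=\{1\}$ give
\[(R^if_{H*}\mathcal F)_x=H^i(H,M)\]
for every $H$. By \eqref{acyc} this vanishes for $i>0$ when $H=B_1\cap P'$.

Now add the $d-e$ missing root subgroups to $B_1\cap P'$ one at a time, in order of decreasing height. If $H=T_1\ltimes N'$ and the next root is $\alpha$, then Lemma \ref{grp} applies with $J=\ker(\alpha|_{T_1})\ltimes N'$. Thus $(R^if_{B_1*}\mathcal F)_x=0$ for $i>d-e$. In other words, $R^if_{B_1*}\mathcal F$ is supported on a closed subset of dimension at most $d-i$. Grothendieck's vanishing theorem and the Leray spectral sequence finish the proof.
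\end{proof}

Call a weight $\kappa$ \emph{regular} if $\kappa_1>\dots>\kappa_n>0$.

\begin{cor}\label{tf}
The map $H^d(X,\Lambda)\to H^d(\partial X,\Lambda)$ is surjective. The $\Lambda$-module $H^d(X,\Lambda)$ is torsion-free, and $H^d_!(X,\Lambda)$ embeds in the product of the $H^d_!(X,V_\kappa\otimes E)^\ord$ over regular $\kappa$.
\end{cor}

\begin{proof}
Let $I$ be the pro-$p$ Iwahori, and let $z\in T(\Q_p)$ be strictly dominant or strictly antidominant. The groups $I\cap z^{-j}Iz^j$ decrease to a conjugate of an open subgroup of $B_1$. Proposition \ref{van} holds for such a subgroup, by Shapiro's lemma and d\'evissage, because $B_1$ is pro-$p$. The operator $[IzI]^j$ factors through pullback to level $I\cap z^{-j}Iz^j$. So $[IzI]$ is nilpotent on $H^i_c(X_I,\Fp)$ for $i>d$.

Taking $z$ dominant shows that the minimal complex for $H^*_c(X,\Lambda)$ lies in degrees $\le d$. This gives the surjectivity. Taking $z$ antidominant and applying Poincar\'e duality shows that the minimal complex for $H^*(X,\Lambda)$ lies in degrees $\ge d$. So $H^d(X,\Lambda)$ is a submodule of its lowest term, which is free. The rest follows since regular weights are Zariski dense in $\operatorname{Spec}\Lambda$.
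\end{proof}

\subsection{Galois representations}

Let $Q$ be an auxiliary datum. At $q\in Q$ we take the level $\wt{\mathfrak p}^1_q$, defined as before from the standard parabolic of $\Sp_{2n}$ with Levi factor $L$. The same torus elements give operators $\wt U_{q,i}$. We always pass to the summand on which $\wt U_{q,a}\wt U_{q,n}$ is $p$-adically invertible. By Casselman's theory, an eigenvector in a representation $\wt\pi_q$ then determines a subquotient of the normalized Jacquet module for $L$. This subquotient is spherical up to a twist of the first factor by $\eta_q\circ\det$.

Let $\wt P_{q,1}$ and $\wt P_{q,2}$ be the monic polynomials, with coefficients in the Hecke algebra, whose roots are its Satake parameters $x_1,\dots,x_a$ and $x_{a+1},\dots,x_n$. Let $\wt P_{q,3}$ have roots $1,x_1^{-1},\dots,x_n^{-1}$. Let $\wt{\mathcal R}_q$ be the product of the $x-q^ex'$, where $e\in\{0,\pm1\}$ and $x,x'$ are roots of two different ones of these three polynomials. At $p$ put
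\[\wt\chi_j=\epsilon^{n+1-j}\theta_j,\qquad\wt\chi_{n+1}=1,\qquad\wt\chi_{2n+2-j}=\wt\chi_j^{-1}\qquad(1\le j\le n).\]
Let $\wt\TT$ be the analogue of $\TT_Q$. Let $\wt\TT^{\rm cl}$ be its quotient acting faithfully on the product in Corollary \ref{tf}.

\begin{prop}\label{sp}
There is a $(2n+1)$-dimensional determinant $\wt D$ of $G_\Q$ over $\wt\TT^{\rm cl}$ with the following properties.
\begin{enumerate}
\item[(a)] At primes $\ell\ne p$ of hyperspecial level it is unramified, and $\wt D(X-\Frob_\ell)$ is the standard Hecke polynomial.
\item[(b)] For $\gamma,\gamma_j\in G_{\Q_p}$ we have $\wt D(X-\gamma)=\prod_j(X-\wt\chi_j(\gamma))$ and $\prod_{j=1}^{2n+1}(\gamma_j-\wt\chi_j(\gamma_j))\sim0$.
\item[(c)] There is an ideal $\mathfrak n$ with $\mathfrak n^c=0$, where $c=(2^nn!)^{|Q|}$, modulo which the following hold for $q\in Q$ and $\sigma$ in inertia at $q$:
\begin{gather*}
\wt D(X-\phi_q)=\wt P_{q,1}\wt P_{q,2}\wt P_{q,3},\\
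\wt{\mathcal R}_q\,(\sigma-\eta_q(\sigma))\,(\wt P_{q,2}\wt P_{q,3})(\phi_q)\sim0,\qquad
\wt{\mathcal R}_q\,(\sigma-1)\,(\wt P_{q,1}\wt P_{q,3})(\phi_q)\sim0 .
\end{gather*}
\end{enumerate}
\end{prop}

\begin{proof}
Interior cohomology is a semisimple Hecke module, built from discrete automorphic representations $\wt\pi$. For regular $\kappa$, no two entries of the infinitesimal character differ by $1$. So the Arthur parameter of $\wt\pi$ is a sum of self-dual cuspidal representations, which are regular algebraic up to twist \cite[Theorem 1.5.2]{Ar}. By \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca}, $\wt\pi$ is tempered and has a de Rham Galois representation $\wt\rho$. Its Hodge--Tate weights are $0$ and $\pm(\kappa_j+n+1-j)$, and its Frobenius-semisimple Weil--Deligne representation at every prime is the parameter of $\wt\pi$. If $\wt\pi_\ell$ is a subquotient of the principal series of $(\nu_1,\dots,\nu_n)$, this parameter has semisimplification $1\oplus\bigoplus\nu_j^{\pm1}$ \cite{Mou}.

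The ordinary exponent of $\wt\pi_p$ is regular, so the ordinary part of $\wt\pi_p$ is a line. The slopes of Frobenius equal the Hodge--Tate weights. Weak admissibility then makes $\wt\rho|_{G_{\Q_p}}$ upper triangular with diagonal $(\wt\chi_j)$. Gluing the determinants of the $\wt\rho$ \cite[Example 2.32]{Ch} gives $\wt D$ with (a) and (b).

On the part of cohomology belonging to $\wt\pi$, the Hecke algebra acts through a commutative algebra of operators on $\bigotimes_q\wt\pi_q^{\wt{\mathfrak p}_q^1}$. This space has dimension at most $c$. So it suffices to check (c) on systems of eigenvalues. The first identity is then clear. The other two follow if the monodromy of $\wt\rho$ at $q$ vanishes whenever $\wt{\mathcal R}_q\neq0$. By purity it is enough to show that all $|x_i|=1$.

The Frobenius eigenvalues form strings $\{yq^{k/2},\dots,yq^{-k/2}\}$ with $|y|=1$. If $\wt{\mathcal R}_q\ne0$, each string lies among the roots of a single $\wt P_{q,j}$. Hence $|x_1\cdots x_a|=|x_{a+1}\cdots x_n|=1$. An irreducible spherical representation of a general linear group embeds in the principal series whose Satake parameters are listed by decreasing absolute value. So $\wt\pi_q$ has an exponent $(x_i)$ with $|x_1|\ge\dots\ge|x_a|$ and $|x_{a+1}|\ge\dots\ge|x_n|$. Casselman's criterion for temperedness gives $|x_1|\le1$ and, if $a<n$, $|x_1\cdots x_{a+1}|\le1$. Therefore all $|x_i|=1$.
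\end{proof}

\section{Galois representations over the ordinary Hecke algebra}\label{s4}

\subsection{An operator which kills the boundary}

\begin{lem}\label{eis}
There is $\beta\in\OO\setminus\{0\}$ with the following property. For every $Q$ there is an element $t_0$ of the profinite spherical Hecke algebra outside $\Sigma\cup Q$ which has eigenvalue $\beta$ on $\pi$ and kills $H^*(\partial Y_Q,\Lambda)$. Moreover $t_0H^*_c(Y_Q,\Lambda)$ is $\Lambda$-torsion.
\end{lem}

\begin{proof}
Let $\TT_k$ be the profinite spherical algebra of $\GL_k$ outside $\Sigma\cup Q$. Let $\TT_k^{\rm gal}$ be its largest profinite quotient carrying a determinant of $G_{\Sigma\cup Q}$ with Frobenius polynomials $P_\ell$. By \cite[Theorem V.4.1]{Sch}, a power of the kernel, depending only on $k$, kills the $\OO/p^b$-cohomology of $\GL_k$ at all sufficiently small levels at $\Sigma\cup Q$.

Fix $\gamma_1,\dots,\gamma_{n^2}\in G_\Q$ such that the $\rho(\gamma_i)$ are a basis of $M_n(E)$. Let $t_1\in\TT_n$ lift $\det(\tr(\gamma_i\gamma_j))\in\TT_n^{\rm gal}$. Its eigenvalue on $\pi$ is nonzero and independent of $Q$.

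Consider a proper Levi subgroup $\prod\GL_{n_k}$. The Satake map to $\widehat\bigotimes\TT^{\rm gal}_{n_k}$ factors through $\TT_n^{\rm gal}$, and carries the determinant to a product of determinants of dimensions $n_k$. For each factor, the minors of size $n_k^2+1$ of the matrix of traces vanish. Indeed this holds for generic matrices, hence for all determinants \cite[Theorem 1.15]{Ch}. As $\sum n_k^2<n^2$, the image of $t_1$ is zero.

In the limit over all levels at $\Sigma\cup Q$, the $\OO/p^b$-cohomology of a boundary stratum is induced from that of its Levi factor. The K\"unneth formula, the stratification and the Hochschild--Serre spectral sequence now show that a power $t_0$ of $t_1$ kills the boundary cohomology at every level. The exponent depends only on $n$.

Interior cohomology in characteristic zero vanishes unless $V_\kappa$ is self-dual up to twist \cite[II.6.12]{BW}. Since $n\ge3$, the other weights are Zariski dense, so $H^*_!(Y_Q,\Lambda)$ is torsion. As $t_0$ kills the kernel of $H^*_c\to H^*_!$, the last assertion follows.
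\end{proof}

\subsection{Local-global compatibility}

Fix a prime $r>n^2$ different from $p$. A \emph{twisting character} is a Dirichlet character of order $r$ and prime conductor outside $\Sigma\cup Q$. By Chebotarev's theorem, for any prime $\ell$ there are infinitely many of them with $\psi(\ell)\neq 0,1$. Fix one, $\psi_0$, with $\psi_0(p)\ne1$. We consider only $Q$ such that $\psi_0(q)\ne0,1$ for $q\in Q$. Put $\omega=\psi_0^{-1}\epsilon$.

Let $\lambda:\TT_Q\to\OO$ be a continuous character which is given by $\pi$ away from $Q$, is trivial on $\Delta_Q$, and sends $U_{q,a}$ and $U_{q,n}$ to units. Let $\TT_{Q,\lambda}$ be the local factor of $\TT_Q$ through which it factors. Over this ring let $P_{q,3}$ be the monic polynomial with roots $\omega(\phi_q)$ and $\omega^2(\phi_q)x^{-1}$, where $x$ runs over the roots of $P_{q,1}P_{q,2}$. Form $\mathcal R_q$ from the $P_{q,j}$ in the same way as $\wt{\mathcal R}_q$.

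\begin{thm}\label{lgc}
There are $t\in\TT_{Q,\lambda}$ and closed ideals $\fa_i\subset\TT_{Q,\lambda}$, for $0\le i<d$, such that
\[t\,\fa_i^{\,c}\,H^i(Y_Q,\Lambda)=0 .\]
Here $\lambda(t)\neq0$ is independent of $Q$, the integer $c$ depends only on $n$, $r$ and $|Q|$, and $c=1$ if $Q=\emptyset$. The ring $\TT_{Q,\lambda}/\fa_i$ carries an $n$-dimensional determinant $D$ of $G_{\Sigma\cup Q}$ with the following properties.
\begin{enumerate}
\item[(a)] $D(X-\Frob_\ell)=P_\ell$ for $\ell\notin\Sigma\cup Q$.
\item[(b)] $D(X-\gamma)=\prod_k(X-\chi_k(\gamma))$ for every Frobenius lift $\gamma\in G_{\Q_p}$. For all $\gamma_j\in G_{\Q_p}$ we have $\prod_{j=1}^{2n+1}(\gamma_j-\mu_j(\gamma_j))\sim0$. Here $(\mu_j)$ is a list, depending only on $i$, of the characters $\chi_k$, $\omega$ and $\omega^2\chi_k^{-1}$, in which $\chi_1,\dots,\chi_n$ occur in this order.
\item[(c)] For $q\in Q$ and $\sigma$ in inertia at $q$, we have $D(X-\phi_q)=P_{q,1}P_{q,2}$ and
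\[\mathcal R_q(\sigma-\eta_q(\sigma))(P_{q,2}P_{q,3})(\phi_q)\sim0,\qquad
\mathcal R_q(\sigma-1)(P_{q,1}P_{q,3})(\phi_q)\sim0 .\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $t$ be the component of $t_0^{d+2}$ in $\TT_{Q,\lambda}$. Fix $i$, and let $B$ be the quotient of $\TT_{Q,\lambda}$ acting faithfully on $tH^i(Y_Q,\Lambda)$. We may assume $B\neq0$.

\emph{Step 1: passage to $\Sp_{2n}$.} Let $\psi$ be a twisting character or the trivial character. Give $X$ principal congruence level at $\Sigma\setminus\{p\}$, the same as that of $Y$, and level $\wt{\mathfrak p}_q^1$ at $Q$. At the conductor of $\psi$ take the kernel of $\psi\circ\det$ on the Siegel parahoric. The stratum $X_P$ is open in $\partial X$. For $?\in\{c,\emptyset\}$ put
\[\Pi_?=R\Gamma_?(Y_Q,\OO/p^b)\otimes(\psi\circ\det),\qquad
M_?=\varprojlim_bH^d\big(T_bN_0,\Ind_{P(\Q_p)}^{\Sp_{2n}(\Q_p)}\Pi_?\big)^\ord .\]
Restriction to the identity double coset away from $p$, followed by projection to the $\psi$-part, gives a surjection $H^d_?(X_P,\Lambda)\to M_?$. It is split over $\Lambda$, compatible with forgetting supports, and equivariant for the unnormalized Satake maps away from $p$ (see \cite[\S\S2--3]{NT1} and \cite[\S\S2.1, 5.4]{ACC}).

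We recall the computation of $M_?$ from \cite[\S5.3]{ACC}. It follows Hauseux \cite{Ha} and is valid for any split group. Filter the induction by the Bruhat cells $Pw\wt B$, with $w$ of minimal length in its coset.
\begin{itemize}
\item Each step is a union of $\wt B(\Z_p)$-stable direct summands, so the filtration stays exact on cohomology.
\item On the cell of $w$, only functions supported on $PwN_0$ contribute to the ordinary part. Shapiro's lemma reduces us to the cohomology of $wN_0w^{-1}\cap P$.
\item The intersection of this group with the unipotent radical of $P$ is $\Z_p^{d-\ell(w)}$, and acts trivially on $\Pi_?$. Only its top cohomology is ordinary, and $T$ acts there by $\prod(\epsilon\circ\alpha)^{-1}$, the product over its roots.
\end{itemize}
So $M_?$ has a filtration with $d+1$ steps, functorial in $\Pi_?$. The graded pieces are sums of the $H_?^{\ell(w)}(Y_Q,\Lambda)$, with a twisted action of $T(\Q_p)$. On the piece of $w$, the $w$-translate of $(\wt\chi_1,\dots,\wt\chi_n)$ acts as $(\psi\epsilon^{-1}\chi_1,\dots,\psi\epsilon^{-1}\chi_n)$. Since $w$ has minimal length, these $n$ characters occur in their given order in the list $(\wt\chi_j)$.

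Choose $w$ with $\ell(w)=i$, and let $s_\psi:\wt\TT\to\TT_{Q,\lambda}$ describe the Hecke action on its piece. At $q\in Q$ it preserves $\eta_q$. It sends $\wt P_{q,1},\wt P_{q,2}$ to the polynomials obtained from $P_{q,1},P_{q,2}$ by multiplying the roots by $\psi\epsilon^{-1}(\phi_q)$.

We claim that $s_\psi$ induces a map $\wt\TT^{\rm cl}\to B$. Let $h\in\wt\TT$ vanish in $\wt\TT^{\rm cl}$. By Corollary \ref{tf}, a torsion class in $H^d(\partial X,\Lambda)$ lifts to $H^d(X,\Lambda)$. A nonzero multiple of the lift is interior, so it is killed by $h$. By torsion-freeness $h$ kills the lift. The map $H^d_c(X_P,\Lambda)\to H^d(X_P,\Lambda)$ factors through $H^d(\partial X,\Lambda)$. Hence $h$ kills the image in $M$ of every torsion element of $M_c$.

Now let $z\in H^i(Y_Q,\Lambda)$. By Lemma \ref{eis}, $t_0z$ lifts to $H^i_c(Y_Q,\Lambda)$, and then to an element $z'$ in the corresponding step of $M_c$. The operator $t_0$ acts on $M_c$ through $R\Gamma_c(Y_Q,\OO/p^b)$, and sends each graded piece into its torsion. So $t_0^{d+2}z'$ is torsion. It follows that $s_\psi(h)tz=0$, as claimed.

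\emph{Step 2: extracting $D$.} This is a variant of Scholze's twisting argument \cite[\S V.3]{Sch}. By Step 1 we have determinants $\wt D_\psi$ over $B$ with
\[\wt D_\psi(1-X\Frob_\ell)=(1-X)\,G_\ell\big(\psi(\ell)X,\psi(\ell)^{-1}X\big),\qquad
G_\ell(u,v)=\prod_{P_\ell(x)=0}(1-\ell xu)\Big(1-\frac v{\ell x}\Big).\]
Since $r>2n$ and $r\in B^\times$, a polynomial $G(u,v)$ of bidegree at most $(n,n)$ can be recovered linearly from the $G(\zeta X,\zeta^{-1}X)$ with $\zeta^r=1$. So for a twisting character $\psi$, the $\wt D_{\psi^j}$ give a continuous function $G^\psi$ on $\{\gamma:\psi(\gamma)\ne1\}$ which interpolates the $G_\ell$. It is unramified outside $\Sigma\cup Q$ and the conductor of $\psi$. By Chebotarev, $G^\psi=G^{\psi'}$ where both are defined.

Suppose that $\gamma$ and $\gamma\nu$ lie in the domain of $G^\psi$, with $\nu$ in the closed normal subgroup generated by inertia at the conductor of $\psi$. Take $\psi'$ of another conductor. Multiplying $\gamma$ by an inertia element there, we may assume $\psi'(\gamma)\ne1$. Then
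\[G^\psi_\gamma=G^{\psi'}_\gamma=G^{\psi'}_{\gamma\nu}=G^\psi_{\gamma\nu}.\]
Thus all the $G^\psi$ come from one continuous function $\gamma\mapsto G_\gamma$ on $G_{\Sigma\cup Q}$. Varying $\psi$, we see that it interpolates every $G_\ell$. Hence for all $\gamma$,
\[\wt D_{\psi_0}(1-X\gamma)=(1-X)\,G_\gamma\big(\psi_0(\gamma)X,\psi_0(\gamma)^{-1}X\big).\]

In particular $\wt D_{\psi_0}$ factors through $G_{\Sigma\cup Q}\times\operatorname{im}\psi_0$. The idempotents of the second factor are central. They split $\wt D_{\psi_0}$ as a product of twists $D_j\otimes\psi_0^j$ of determinants $D_j$ of $G_{\Sigma\cup Q}$ \cite[\S2]{Ch}. Evaluating on the second factor shows that $D_1,D_0,D_{-1}$ have dimensions $n,1,n$. Evaluate at $(\gamma,\zeta)$ and compare the terms with equal degrees in $\zeta$ and $X$. We find $D_1(1-u\gamma)=G_\gamma(u,0)$. So $D=D_1\otimes\epsilon$ satisfies (a).

\emph{Step 3: the local identities.} Let $\fa_i$ be the preimage of the closed ideal of $B$ generated by the images of the ideals $\mathfrak n$ of Proposition \ref{sp}, for the $r$ characters $\psi_0^j$. That ideal is nilpotent of bounded exponent, and is zero if $Q=\emptyset$.

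The character $\psi_0$ is nontrivial on $\phi_q$ and on Frobenius lifts at $p$. At these elements $G_\gamma$ is therefore determined by Proposition \ref{sp}, which gives the stated characteristic polynomials. To get the other identities, multiply those of Proposition \ref{sp} for $\psi_0$ by the idempotent of $D_1$, and twist by $\omega$.
\end{proof}

\subsection{From determinants to deformations}

Let $A$ be an Artinian local $E$-algebra with residue field $E$. An $A$-valued determinant with absolutely irreducible reduction comes from a representation $\rho_A$, unique up to conjugation \cite[Theorem 2.22]{Ch}. Its image spans $M_n(A)$, so $x\sim0$ means $\rho_A(x)=0$.

\begin{lem}\label{rep}
If $\rho_A$ satisfies (b) for characters $\chi_k$ lifting those of $\pi$, then $\rho_A|_{G_{\Q_p}}$ is conjugate to an upper triangular representation with diagonal $(\chi_1,\dots,\chi_n)$. If $\rho_A$ satisfies (c) and $\mathcal R_q$ is a unit, then
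\[A^n=\ker P_{q,1}(\phi_q)\oplus\ker P_{q,2}(\phi_q),\]
and $\sigma$ acts on the two summands by $\eta_q(\sigma)$ and $1$.
\end{lem}

\begin{proof}
On inertia the reductions of the $\mu_j$ are distinct powers of $\epsilon$. So they take distinct values on some Frobenius lift $\gamma$. Then $A^n$ is a sum of free lines on which $\gamma$ acts by the $\chi_k(\gamma)$. Put $W_{2n+1}=A^n$, and let $W_{j-1}$ be the span of the $(\gamma'-\mu_j(\gamma'))W_j$ for $\gamma'\in G_{\Q_p}$. Then $W_0=0$, and $G_{\Q_p}$ acts on $W_j/W_{j-1}$ by $\mu_j$. Hence $W_j$ is the sum of the lines belonging to those $\chi_k$ which occur among $\mu_1,\dots,\mu_j$. This gives the flag. The second statement holds because the $P_{q,j}$ are pairwise coprime.
\end{proof}

\section{Galois cohomology and Taylor--Wiles primes}\label{s5}

\subsection{Selmer groups}

Take $Q=\emptyset$. Since $H^{q_0+l_0}(F_\pi)\ne0$, the character $\lambda$ kills $\fa_{q_0+l_0}$. So Lemma \ref{rep} applies to $\rho$: its restriction to $G_{\Q_p}$ is triangular, with diagonal characters equal to $\epsilon^{1-k}$ on inertia. As $\pi_p$ is unramified and generic, no ratio of these characters equals $\epsilon$. Hence $\rho$ is crystalline and satisfies the conditions (REG) and (REG*) of \cite{KR}.

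Let $R^\ord$ be the ring of deformations of $\rho:G_\Sigma\to\GL_n(E)$ for which this flag lifts. The characters $\epsilon^{k-1}\chi_k$ make it a $\hL$-algebra. Let $H^1_\ord$ be its tangent space, and let $\mathfrak b\subset\ad\rho$ be the stabilizer of the flag. Then $H^1_f(\Q_p,\mathfrak b)=H^1_f(\Q_p,\ad\rho)$, by comparing dimensions. The weight gives an isomorphism
\[H^1(\Q_p,\mathfrak b)/H^1_f(\Q_p,\mathfrak b)\cong\ft\]
by \cite[Corollary 7.4]{KR}. By definition $\Phi(v)(y)$ is the local Tate pairing of $y\in V$ with a lift of $v$. By \eqref{H}, the Bloch--Kato condition at $\ell\in\Sigma\setminus\{p\}$ imposes nothing on $\ad\rho$, and asks for local triviality on $\ad\rho(1)$. Poitou--Tate duality gives an exact sequence \cite[Proposition 7.6]{KR}
\begin{equation}\label{PT}
0\to H^1_f(\Q,\ad\rho)\to H^1_\ord\to\ft\xrightarrow{\ \Phi\ }V^\vee .
\end{equation}
Put $h^1_f=\dim H^1_f(\Q,\ad\rho)$. The centralizer of an involution in $M_n(E)$ has dimension at least $\lceil n^2/2\rceil$. So the Greenberg--Wiles formula gives
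\begin{equation}\label{GW}
\dim V=h^1_f+\dim H^0(\mathbb R,\ad\rho)-1-\binom n2\ \ge\ h_f^1+l_0 .
\end{equation}

\subsection{The choice of primes}

For $\gamma\in G_\Sigma$ and an eigenvalue $\alpha$ of $\rho(\gamma)$, let $e_{\gamma,\alpha}$ be the projector onto the generalized eigenspace. If $\epsilon(\gamma)=1$, then $y\mapsto\tr(e_{\gamma,\alpha}\,y(\gamma))$ is a well-defined functional on $V$.

\begin{lem}\label{tw}
These functionals span $V^\vee$.
\end{lem}

\begin{proof}
Let $G'=\ker\epsilon$. If $\rho|_{G'}$ were reducible, then $\rho\cong\rho\otimes\nu$ for a nontrivial character $\nu$ of $\operatorname{Gal}(\Q(\mu_{p^\infty})/\Q)$. This is impossible, since inertia at $p$ acts through $1,\epsilon^{-1},\dots,\epsilon^{1-n}$. So the Zariski closure of $\rho(G')$ is irreducible, hence reductive, and its semisimple elements contain a dense open subset. Therefore the semisimple elements of $\rho(G')$ span $M_n(E)$. So do the $e_{\gamma,\alpha}$ with $\gamma\in G'$.

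No open normal subgroup has invariants on $\ad\rho(1)$. Otherwise some irreducible constituent $\rho'$ of the restriction would be isomorphic to the Tate twist of one of its conjugates. Iterating, $\rho'\cong\rho'(k)$ for some $k>0$, which contradicts the determinant. Put $G''=G'\cap\ker\rho$. The Lie algebra of $G_\Sigma/G''$ is reductive, and acts on $\ad\rho(1)$ semisimply and without invariants. So its cohomology vanishes, and $H^1(G_\Sigma/G'',\ad\rho(1))=0$ by Lazard's theorem.

Thus for $0\neq y\in V$ there is $\nu\in G''$ with $y(\nu)\ne0$. Choose $\gamma\in G'$ and $\alpha$ with $\tr(e_{\gamma,\alpha}y(\nu))\ne0$. As $y(\nu\gamma)=y(\nu)+y(\gamma)$, one of $(\gamma,\alpha)$ and $(\nu\gamma,\alpha)$ detects $y$.
\end{proof}

Fix pairs $(\gamma_j,\alpha_j)$, for $1\le j\le g$, whose functionals span $V^\vee$. Let $e_j$ be the projectors and $a_j$ their ranks. As $r>n^2$, there are $r$-th roots of unity $\zeta_j\ne1$ such that $\zeta_j^2xx'\ne1$ for all eigenvalues $x,x'$ of $\rho(\gamma_j)$. By Chebotarev there are auxiliary data $Q_N=\{q_{1,N},\dots,q_{g,N}\}$ of level $N$, with integers $a_j$, such that
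\[\psi_0(q_{j,N})=\zeta_j,\qquad\phi_{q_{j,N}}\to\gamma_j\text{ in }G_\Sigma .\]
We index the objects attached to $q_{j,N}$ by $j$. Let $\lambda_N:\TT_{Q_N}\to\OO$ be the character, as in \S\ref{s4}, which gives the $U_{j,i}$ the values for which, at $q=1$,
\[P_{j,1}=(X-\alpha_j)^{a_j},\qquad P_{j,1}P_{j,2}=\det(X-\rho(\gamma_j)).\]
By the choice of $\zeta_j$, the limit of $\lambda_N(\mathcal R_j)$ is nonzero.

Choose generators $\sigma_{j,N}$ of tame inertia. They give surjections from $S_\infty=\Lambda[[y_1,\dots,y_g]]$ to $\Lambda[\Delta_{Q_N}]$, with $1+y_j\mapsto\eta_j(\sigma_{j,N})$. Put $S=\hL[[y_1,\dots,y_g]]$ and $s=\dim S=n+g$.

\section{Patching}\label{s6}

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. ``For most $N$'' means for all $N$ in a member of $\mathcal U$.

\subsection{The deformation ring}

Fix a lattice in $\rho$, and let $L_0$ be the field cut out by its reduction and by $\mu_p$. Let $\Gamma_Q$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $L_0$ unramified outside $\Sigma\cup Q$. Deformations of $\rho$ factor through $\Gamma_\emptyset$, and the determinants of Theorem \ref{lgc} factor through $\Gamma_Q$ \cite[Lemma 3.8]{Ch}.

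By class field theory the $\Gamma_{Q_N}$ have boundedly many generators. So they are quotients of a single free profinite group $\mathcal G$ of finite rank. Let $\Gamma_\infty$ be the limit of those finite quotients of $\mathcal G$ which factor through $\Gamma_{Q_N}$ for most $N$. Every sequence of elements of the $\Gamma_{Q_N}$ has a limit in $\Gamma_\infty$ along $\mathcal U$. In this way we obtain a surjection $\Gamma_\infty\to\Gamma_\emptyset$ and elements $\phi_j,\sigma_j$. We also obtain a homomorphism $G_{\Q_p}\to\Gamma_\infty$, which is continuous since $G_{\Q_p}$ is finitely generated. The $\sigma_j$ generate the kernel of $\Gamma_\infty\to\Gamma_\emptyset$ as a closed normal subgroup, as one checks on finite quotients.

Let $R_\infty$ be the ring of those deformations of $\rho:\Gamma_\infty\to\GL_n(E)$ which satisfy two conditions. First, the flag at $p$ lifts. Second, $\sigma_j$ acts by a scalar on the summand lifting the generalized $\alpha_j$-eigenspace of $\phi_j$, and trivially on the complementary summand. Sending $1+y_j$ to this scalar makes $R_\infty$ an $S$-algebra, and
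\begin{equation}\label{spec}
R_\infty/(y_1,\dots,y_g)=R^\ord .
\end{equation}

\begin{prop}\label{tan}
The map from the tangent space of $R_\infty$ to that of $S$ has kernel $H^1_f(\Q,\ad\rho)$. Its image has dimension at most $s-\dim V$. In particular $R_\infty$ has embedding dimension at most $s-l_0$.
\end{prop}

\begin{proof}
The kernel is given by \eqref{spec} and \eqref{PT}. Let $\xi$ be a tangent vector with image $(v,(v_j))\in\ft\oplus E^g$, so that $\xi(\sigma_j)=v_je_j$. Let $y\in V$. After scaling, both are integral cocycles, and $y$ is an integral coboundary at each $\ell\in\Sigma\setminus\{p\}$.

For each $k$, the reduction of $\xi$ modulo $p^k$ is a cocycle on $G_{\Sigma\cup Q_N}$ for most $N$. The sum of the local invariants of its cup product with $y$ is zero. At $q_{j,N}$ the class $y$ is unramified. So the invariant there is $\tr(\xi(\sigma_{j,N})y(\phi_{q_{j,N}}))$, times a unit depending only on $\sigma_{j,N}$. In the limit we get
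\[\Phi(v)(y)+\sum_jc_jv_j\tr(e_jy(\gamma_j))=0,\]
with $c_j\in\Z_p^\times$ independent of $\xi$ and $y$. By the choice of the $\gamma_j$, these are $\dim V$ independent conditions on $(v,(v_j))$. The last assertion follows from \eqref{GW}.
\end{proof}

\subsection{The complex}

Put $\mathbf T=\prod_{\mathcal U}\TT_{Q_N}$, and let $\lambda_\infty:\mathbf T\to\OO$ be the limit of the $\lambda_N$.

\begin{prop}\label{cx}
There is a minimal perfect complex $F$ of $S$-modules with an $S_\infty$-algebra map $\mathbf T\to\End_{D(S)}(F)$. There is an isomorphism $F\otimes_S\hL\cong F_1$, equivariant for $\theta$ and the spherical operators. The ring $\mathbf T$ acts on $F\otimes_SE$ through $\lambda_\infty$.
\end{prop}

\begin{proof}
Let $\fm$ be the maximal ideal of $S_\infty$, and put
\[C_\infty=\varprojlim_k\prod\nolimits_{\mathcal U}C_{Q_N}/\fm^k .\]
Its terms are completions of free $S_\infty$-modules, possibly of infinite rank, so they are flat. The ring $\mathbf T$ acts on it up to homotopy. We first study $H^*(C_\infty\otimes_{S_\infty}E)$. To ease the notation we take $g=1$ and drop the index $j$. In general one takes products over $j$.

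Patch the complexes of Iwahori level at $Q_N$ in the same way, and let $M$ be the cohomology of the result tensored with $E$. Since $q_N\to1$, the Iwahori--Hecke algebras act on $M$ through the group algebra of $\Z^n\rtimes W$, where $W=S_n$. Let $W_L=S_a\times S_{n-a}$. Pullback and trace identify
\[H^*(C\otimes E)=M^W,\qquad H^*(C_\infty\otimes E)=M^{W_L}.\]
Write $E[\Z^n]=E[x_1^{\pm1},\dots,x_n^{\pm1}]$, and let $Z\subset Z_L$ be the invariants of $W$ and $W_L$. On $M^{W_L}$ we have $P_1=\prod_{i\le a}(X-x_i)$ and $P_2=\prod_{i>a}(X-x_i)$. So $Z_L$ is generated by the $U_i$ and the inverses of $U_a$ and $U_n$. On $H^*_\pi\subset M^W$, the ring $Z$ acts through the eigenvalues of $\rho(\gamma)$.

Put $\mathrm{Res}=\prod_{i\le a<k}(x_i-x_k)$, and write
\[\prod_{i\le a<k}(x_i\otimes1-1\otimes x_k)=\sum_\nu b_\nu\otimes b'_\nu\qquad(b_\nu,b'_\nu\in Z_L).\]
Then $\sum b_\nu w(b'_\nu)=0$ for $w\notin W_L$. So for $z\in M^{W_L}$,
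\[\mathrm{Res}\cdot z=\sum_\nu b_\nu\sum_{w\in W/W_L}w(b'_\nu z)\ \in\ Z_LM^W .\]
The space $Z_LM^W$ is finite-dimensional, and $\lambda_\infty(\mathrm{Res})\ne0$. Let $M_\lambda\subset M^{W_L}$ be the generalized $\lambda_\infty$-eigenspace of $Z_L$ and the spherical operators. It follows that $M_\lambda$ is finite-dimensional and is cut out by a polynomial in finitely many of these operators. It is a quotient of $H^*_\pi\otimes_E(Z_L\otimes_ZE)_{\lambda_\infty}$.

The last local ring is $E$, because a factorization into coprime monic factors deforms uniquely. So the projection $H^*_\pi\to M_\lambda$ is onto, and $Z_L$ acts on $M_\lambda$ by scalars. The projection is also injective. Indeed $W$ permutes transitively the generalized eigenspaces of $E[\Z^n]$ on $E[\Z^n]H_\pi^*$, so a nonzero $W$-invariant vector has a nonzero component in each.

Using $u_\Sigma$ as well, we find a polynomial $u$ in finitely many Hecke operators which acts on $H^*(C_\infty\otimes E)$ as a projector onto a copy of $H_1^*$. The complex $C_\infty\otimes S/\fm_S^k$ is a bounded complex of free modules over an Artinian ring, so it has a minimal model. On that model $u^2-u$ vanishes modulo $\fm_S$, hence is nilpotent. The summand on which $u$ is invertible is a minimal complex of finite rank. These summands are compatible as $k$ varies, and we let $F$ be their limit. The ring $\mathbf T$ commutes with $u$ up to homotopy. So it acts on each summand, and on $F$, since the groups of homotopies involved have finite length. Pullback followed by projection gives a map $F_1\to F\otimes_S\hL$. It is an isomorphism modulo the maximal ideal, hence an isomorphism.

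Finally let $z\in H^*(C\otimes\OO)$ be an eigenclass for $\pi$, and let $z_N$ be its pullback to parahoric level at $Q_N$. Every generator of $\TT_{Q_N}$ other than the $U_i$ acts on $z_N$ through $\lambda_N$. Therefore
\[(\ker\lambda_N)z_N=\sum_i(U_i-\lambda_N(U_i))\TT_{Q_N}z_N .\]
Pass to the limit and apply $u$. As the $U_i$ act on $M_\lambda$ through $\lambda_\infty$, we see that $\ker\lambda_\infty$ kills $F\otimes E$.
\end{proof}

\subsection{Comparison of the two}

Let $T_\infty$ be the $S$-subalgebra of $\End_{D(S)}(F)$ generated by $\mathbf T$. It is finite over $S$, and by Proposition \ref{cx} it is local with residue field $E$.

\begin{prop}\label{sur}
For every prime $\mathfrak P$ of $T_\infty$ there is a surjection of $S$-algebras $R_\infty\to T_\infty/\mathfrak P$.
\end{prop}

\begin{proof}
Let $t_N$ and $\fa_{i,N}$ be given by Theorem \ref{lgc} for $(Q_N,\lambda_N)$. The ideal $(t_N\prod_i\fa_{i,N}^c)^d$ acts on $C_{Q_N}$ by null-homotopic maps. The element $(t_N)$ is a unit in $T_\infty$, as $\lambda_\infty$ does not vanish on it. So there is an $i$ such that $\mathbf T\to T_\infty/\mathfrak P$ factors through $\prod_{\mathcal U}B_N$, where $B_N=\TT_{Q_N,\lambda_N}/\fa_{i,N}$. Let $A$ be an Artinian quotient of $T_\infty/\mathfrak P$, and let $\varphi:\prod_{\mathcal U}B_N\to A$ be the resulting map. We first prove that $\varphi$ is a limit of continuous maps.

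The local ring $B_N$ is topologically generated by $S_\infty$, the values of the $\chi_k$, the coefficients of the $P_{j,k}$, and the coefficients of characteristic polynomials of $D$. A bounded number of these elements suffice, because pseudodeformation rings of $\mathcal G$ are Noetherian \cite[Proposition 3.7]{Ch}; compare \cite[Lemma 2.13]{NT2}. So there are surjections $\mathcal P=\OO[[Z_1,\dots,Z_e]]\to B_N$, with $e$ fixed, which send the variables to such elements minus constants.

Pull $\varphi$ back to the ultrapower ${}^*\mathcal P$. After translating the variables we may assume that $\varphi(Z_\nu)\in\fm_A$. Then $\varphi$ factors through ${}^*\mathcal P/(Z)^k={}^*\OO[Z]/(Z)^k$ for some $k$. The ideal $\bigcap_bp^b\,{}^*\OO$ equals its own square and maps into $\fm_A$. So it maps to zero, and $\varphi$ factors through $\OO[Z]/(Z)^k$. Thus the image $A^\circ$ of $\varphi$ is finite over $\OO$, and is generated by the $\varphi(Z_\nu)$. For each $b$, the map $\mathcal P\to A^\circ/p^b$ factors through $B_N$ for most $N$. For otherwise $\varphi$ would be nonzero on a sequence of elements of the kernels of $\mathcal P\to B_N$.

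The group $\mathcal G$ has only finitely many $n$-dimensional determinants over a given finite ring. So the determinants of Theorem \ref{lgc} converge along $\mathcal U$ to a determinant of $\Gamma_\infty$ over $A^\circ$. It lifts $\rho$ and satisfies (b) and (c), and the $\mathcal R_j$ are units in $A$. By Lemma \ref{rep} it defines a map of $S$-algebras $R_\infty\to A$. The image contains the characteristic polynomials and the values of the $\chi_k$. It contains the coefficients of $P_{j,1}$ and $P_{j,2}$, which are the characteristic polynomials of $\phi_j$ on the two summands. So it contains $A^\circ$, and the map is surjective. Now take the limit over $A$.
\end{proof}

\section{The derived Hecke action and the dual Selmer group}\label{s7}

\subsection{The ordinary complex and the deformation ring}

\begin{proof}[Proof of Theorem \ref{B} and Theorem \ref{A}(1)]
The complex $F$ lies in degrees $[q_0,q_0+l_0]$, and has rank $\binom{l_0}i$ in degree $q_0+i$. By \cite[Lemma 6.2]{CG}, the cohomology of such a complex has dimension at least $s-l_0$, and in case of equality it is concentrated in the top degree. This dimension equals $\dim T_\infty$. Choose $\mathfrak P$ with $\dim T_\infty/\mathfrak P=\dim T_\infty$. Propositions \ref{tan} and \ref{sur} show that equality holds, that $R_\infty$ is regular of dimension $s-l_0$, and that $R_\infty\cong T_\infty/\mathfrak P$.

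The last two terms of $F$ have ranks $l_0$ and $1$. So $F$ is the minimal resolution of $S/J$, where $J$ has $l_0$ generators and height $l_0$. These generators form a regular sequence, and $F$ is their Koszul complex. Moreover $\End_{D(S)}(F)=S/J=T_\infty$.

In particular $S\to R_\infty$ is onto. By Proposition \ref{tan} we get $h^1_f=0$ and $s-l_0\le s-\dim V$. With \eqref{GW} this proves Theorem \ref{A}(1).

Let $f=(f_1,\dots,f_{l_0})$ be the images in $\hL$ of the generators of $J$. By Proposition \ref{cx}, $F_1$ is the Koszul complex of $f$, and each Hecke operator acts on it, up to homotopy, as an element of $\hL$. An element of $\hL$ is null-homotopic on this complex exactly when it lies in $(f)$. Hence $\TT_\pi=\hL/(f)$.

The surjection $S/J\to R_\infty$ and \eqref{spec} give a surjection of $\hL$-algebras $\hL/(f)\to R^\ord$. For the other direction we use Theorem \ref{lgc} with $Q=\emptyset$, where $c=1$. The module $H^{q_0+l_0}(F_1)=\hL/(f)$ is a summand of $H^{q_0+l_0}(Y,\Lambda)\otimes\hL$ on which $t$ is invertible. So it is killed by $\fa_{q_0+l_0}$. By Lemma \ref{rep} we get a map of $\hL$-algebras $R^\ord\to\hL/(f)$. The two maps are mutually inverse.
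\end{proof}

\begin{cor}
The following are equivalent: $\dim R^\ord=n-l_0$; the $\hL$-module $H^*(F_\pi)$ has dimension $n-l_0$; the cohomology of $F_\pi$ is concentrated in degree $q_0+l_0$. They hold if $n=3$ or $4$.
\end{cor}

\begin{proof}
Each condition says that $f$ is a regular sequence. For $n=3,4$ we have $l_0=1$, and $f_1\ne0$ because $H^*(F_\pi)$ is torsion by Lemma \ref{eis}.
\end{proof}

Thus the two dimension conjectures 5.2 and 8.3 of \cite{KR} are equivalent for $\GL_n$.

\subsection{Factorization, faithfulness and generation}

\begin{proof}[Proof of Theorem \ref{A}(2) and (3)]
By \S\ref{pipart} it suffices to treat $H^*_1$. Write $F_1^{q_0+i}=\bigwedge^i\hL^{l_0}$, with differential $f\wedge-$. Then $H_1^{q_0+i}=\bigwedge^iE^{l_0}$. Let $df:\ft\to E^{l_0}$ be the derivative of $f$ at the origin. After base change along the map $\hL\to E[\varepsilon]$ defined by $v\in\ft$, the differential becomes $\varepsilon\,df(v)\wedge-$. So, up to a sign convention, $v$ acts on $H_1^*$ by $df(v)\wedge-$.

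The kernel of $df$ is the tangent space of $\hL/(f)=R^\ord$. By \eqref{PT} it equals $\ker\Phi$. As $\dim V^\vee=l_0$, there is an isomorphism $\iota:V^\vee\to E^{l_0}$ with $\iota\circ\Phi=df$. Let $\bigwedge^*V^\vee$ act on $H_1^*$ through $\iota$ by exterior multiplication. This action is free of rank one on the bottom degree, and its composite with $\bigwedge^*\Phi$ is the derived diamond action. This proves (2).

The subspace $(\bigwedge^i\ft)H^{q_0}_1$ is $\bigwedge^i(\operatorname{im}df)$, of dimension $\binom{l_0-\delta}{i}$. So generation holds if and only if $\delta=0$, that is, if and only if $df$ is surjective. This is the condition for $\hL/(f)$ to be smooth of dimension $n-l_0$.
\end{proof}

\appendix

\section{Automorphic induction and Leopoldt's conjecture}\label{app}

Hida \cite{Hi} used automorphic induction to deduce Leopoldt's conjecture from his dimension conjecture. Theorem \ref{A} turns this link into an equality of defects.

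Let $L/\Q$ be a solvable Galois CM field of degree $n\ge4$ in which $p$ splits completely. Number its embeddings $0,\dots,n-1$ so that complex conjugation exchanges $k$ and $n-1-k$. There is an algebraic Hecke character $\chi$ of $L$, unramified above $p$, with Hodge--Tate weight $k$ at the $k$-th embedding. Its conjugates are distinct. So $\rho=\Ind_{G_L}^{G_\Q}\chi$ is irreducible, and belongs to a cuspidal $\pi$ by \cite{ArCl}. This $\pi$ contributes to cohomology with constant coefficients. It is unramified at $p$, and ordinary there because the Frobenius slopes are $0,\dots,n-1$. At each $\ell\neq p$ all Frobenius eigenvalues have the same weight, so \eqref{H} holds.

\begin{prop}
For this $\pi$, the number $\delta$ is the Leopoldt defect of $L$ at $p$. So the derived diamond operators generate $H^*_\pi$ over its bottom degree if and only if Leopoldt's conjecture holds for $(L,p)$. If $L$ is abelian, they do generate, and $R^\ord$ is smooth of dimension $n/2+1$.
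\end{prop}

\begin{proof}
The diagonal matrices form a direct summand $\Ind_{G_L}^{G_\Q}E$ of $\ad\rho$. So $V$ contains $H^1_f(L,E(1))=\OO_L^\times\otimes E$, which has dimension $n/2-1=l_0$. By Theorem \ref{A}(1) this is all of $V$. By local class field theory the transpose of $\Phi$ is, up to sign, the regulator $u\mapsto(\log_p u)_{v\mid p}$. Its kernel has dimension $\delta$. Now apply Theorem \ref{A}(3), and Brumer's theorem \cite{Br} in the abelian case.
\end{proof}

\begin{thebibliography}{BLGGT}
\small
\bibitem[AC]{AC} L. A'Campo, \emph{Rigidity of automorphic Galois representations over CM fields}, IMRN (2024).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem[ACC+]{ACC} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
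\bibitem[Ar]{Ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[ArCl]{ArCl} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[Br]{Br} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika 14 (1967).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
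\bibitem[CGH+]{CGH} A. Caraiani, D. Gulotta, C.-Y. Hsu, C. Johansson, L. Mocz, E. Reinecke, S.-C. Shih, \emph{Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations}, Compos. Math. 156 (2020).
\bibitem[CGJ]{CGJ} A. Caraiani, D. Gulotta, C. Johansson, \emph{Vanishing theorems for Shimura varieties at unipotent level}, arXiv:1910.09214.
\bibitem[Ch]{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414, 2014.
\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, 1990.
\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'ENS 31 (1998).
\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HT]{HT} D. Hansen, J. Thorne, \emph{On the $\GL_n$-eigenvariety and a conjecture of Venkatesh}, Selecta Math. 23 (2017).
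\bibitem[Ha]{Ha} J. Hauseux, \emph{Extensions entre s\'eries principales $p$-adiques et modulo $p$ de $G(F)$}, J. Inst. Math. Jussieu 15 (2016).
\bibitem[Hi]{Hi} H. Hida, \emph{Automorphic induction and Leopoldt type conjectures for $\GL(n)$}, Asian J. Math. 2 (1998).
\bibitem[KR]{KR} C. Khare, N. Ronchetti, \emph{Derived Hecke action at $p$ and the ordinary $p$-adic cohomology of arithmetic manifolds}, arXiv:2004.06241. Numbering refers to the version of April 2020.
\bibitem[KT]{KT} C. Khare, J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
\bibitem[Mo]{Mo} D. Molin, \emph{On derived Galois deformation rings in characteristic 0 and a conjecture of Venkatesh}, arXiv:2611.28988.
\bibitem[Mou]{Mou} A. Moussaoui, \emph{Centre de Bernstein dual pour les groupes classiques}, Represent. Theory 21 (2017).
\bibitem[NT1]{NT1} J. Newton, J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
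\bibitem[NT2]{NT2} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pan]{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Th]{Th} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.
\bibitem[Ve]{Ve} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).
\end{thebibliography}

\end{document}
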